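\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def \C{{\bf C}}
\def \Z{{\bf Z}}
\def \R{{\bf R}}
\def \N{{\bf N}}
\def \P{{\bf P}}

\begin{document}
\begin{center}
{\LARGE Large Symplectic Balls in the Product of a Projective Hypersurface With a Plane}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

This paper concerns the converse of Gromov's non-squeezing theorem. Let $B^{2n}(c)\subset\R^{2n}$ be the open ball of capacity $c=\pi r^2$. The Gromov width $w(X)$ of a symplectic $2n$-manifold $X$ is the supremum of those $c$ for which $B^{2n}(c)$ embeds symplectically in $X$.

Suppose that a projective manifold $X$ with a K\"ahler form is covered by rational curves of area at most $\rho$. By Koll\'ar \cite{Ko} and Ruan \cite{R}, it has a nonzero genus zero Gromov-Witten invariant with a point insertion in a class of area at most $\rho$. Gromov's argument \cite{Gr} then gives $w(X)\le\rho$. Taking $X=M\times\P^1$ with a large second factor, one sees that $w(M\times\R^2)$ is finite when $M$ is uniruled. If $M$ is not uniruled, this obstruction disappears, and the volume of $M\times\R^2$ is infinite.
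\vskip 0.1in
\noindent
{\bf Question:} {\it For which projective manifolds $M$ does $M\times\R^2$ contain symplectic balls of every capacity?}
\vskip 0.1in
For curves, the answer is that the genus must be positive. This goes back to an observation of Polterovich; see \cite{CHLS}, Section 3.8, where the behavior of capacities under the product with $\R^2$ is discussed. Guth \cite{Gu} showed that a punctured torus is already enough, and Latschev, McDuff and Schlenk \cite{LMS} obtained sharp packing results for the product of a torus with a disc. These constructions use the fundamental group of $M$. Cattalani \cite{Ca} found large balls in $S^2\times\R^4$, but for a form which is not the product form.

Our purpose is to treat hypersurfaces and complete intersections. In complex dimension at least two they are simply connected, and we know of no earlier answer for any of them outside the Fano range. They carry the Fubini-Study form, normalized so that a line has area one. We write $m$ for the complex dimension of $M$.
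\vskip 0.1in
\noindent
{\bf Theorem A (Corollary 2.7).} {\it Let $M\subset\P^{m+1}$ be a smooth hypersurface of degree $d\ge 3m^{1.27}$. Then the whole standard $\R^{2m+2}$ embeds symplectically in $M\times\R^2$. For $m\le4$ it is enough that $d\ge3m$.}
\vskip 0.1in
The width is finite for $d\le m+1$, since $M$ is then Fano. So the degree from which it becomes infinite lies between $m+2$ and $\lceil 3m^{1.27}\rceil$. For surfaces we can say more.
\vskip 0.1in
\noindent
{\bf Theorem B (Theorem 2.8).} {\it Let $M$ be a smooth complete intersection surface in a projective space, other than a K3 surface. Then $w(M\times\R^2)$ is finite if and only if $M$ is uniruled. If $M$ is not uniruled, $\R^6$ embeds symplectically in $M\times\R^2$.}
\vskip 0.1in
Theorem A is a special case of Theorem 2.6, which allows any codimension, any projective ambient manifold and any K\"ahler form on it. For example, a complete intersection of quadrics and cubics of degrees $d_i$ has $w(M\times\R^2)=\infty$ when $\sum(d_i-1)\ge2m$, while it is Fano when $\sum(d_i-1)\le m$.

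Our embeddings have the largest order of magnitude that the volume allows. Let $S^2(A)$ be the sphere of area $A$.
\vskip 0.1in
\noindent
{\bf Theorem C (Theorem 5.1).} {\it Let $M$ be as in Theorem A, or a complete intersection surface of general type. There are constants $\kappa,\kappa'>0$ such that
$$\kappa A^{1/(m+1)}\le w(M\times S^2(A))\le\kappa' A^{1/(m+1)}\qquad\mbox{for all }A\ge1.$$}
\vskip 0.1in
The Seshadri constants of these simply connected projective manifolds stay bounded as $A\to\infty$. Thus the balls in Theorem C are much larger than those obtained by blowing up a point of $M\times\P^1$ as in \cite{MP}.

We do not answer the Question for all $M$. In particular, K3 surfaces and the hypersurfaces of intermediate degree remain open (cf. Section 6).

The proof has two parts. First, we embed large balls in the product of $\R^2$ with $m$ punctured tori. Their existence already follows by iterating Guth's lemma. We give a single explicit map, which combines his wrapping idea with Traynor's model of the ball \cite{T} and fills the volume asymptotically. The passage from balls to all of $\R^{2m+2}$ is a limiting argument of the kind used by Pelayo and V\~u Ng\d{o}c \cite{PV}.

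Second, we find a product of $m$ punctured tori inside $M$. It is enough to find one in an affine variety given by equations of the same degrees, because a rescaled piece of that variety can be planted in $M$. Such planting was used for Lagrangian submanifolds by Gayet \cite{Ga}. The main point is to keep the degree small. Replacing a variable by $u^2+v^3$ plus a constant adds one punctured torus. We make these substitutions along an unbalanced binary tree, and the degree then grows only like $m^{1.27}$.

In Section 2 we state three propositions and deduce Theorems A and B from them. Section 3 contains the construction of the balls. The other two propositions are proved in Section 4. Section 5 treats closed manifolds, and Section 6 describes what is left open.

\section{Handles and affine models}

All embeddings between symplectic manifolds below are symplectic. Let $S(a)$ be the punctured torus $(\R^2\setminus\Z^2)/\Z^2$ with the form $a\,dt\wedge dp$, and let $D(A)=B^2(A)$.

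We use the following case of a theorem of Greene and Shiohama \cite{GS}: two diffeomorphic connected surfaces with one end and the same total area, finite or infinite, are symplectomorphic. In particular, for $a'<a$, the surface $S(a')$ embeds in $S(a)$ with relatively compact image, namely as the complement of a closed disc around the puncture.
\vskip 0.1in
\noindent
{\bf Definition 2.1.} {\it A symplectic $2m$-manifold has enough handles if $S(a)^m$ embeds in it for some $a>0$.}
\vskip 0.1in
After decreasing $a$, we may always assume that the image is relatively compact. The property does not change if the form is multiplied by a positive constant. For a smooth strictly plurisubharmonic function $\psi$, put $\omega_\psi=i\partial\bar\partial\psi$.
\vskip 0.1in
\noindent
{\bf Definition 2.2.} {\it An affine model of dimension $m$ and type $(d_1,\dots,d_k)$ is a nonempty set
$$V=\{F_1=\dots=F_k=0\}\subset\C^{m+k},$$
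where the $F_i$ are polynomials, such that

(1) $\deg F_i\le d_i$, and $dF_1,\dots,dF_k$ are independent at every point of $V$;

(2) there is a smooth strictly plurisubharmonic function $\psi$ on $V$ for which $(V,\omega_\psi)$ has enough handles.}
\vskip 0.1in
Condition (2) depends only on the complex manifold $V$. The point $\{z=0\}\subset\C$ is a model of dimension $0$ and type $(1)$. The curve
$$E=\{(\xi,\eta)\in\C^2:\ \xi^2+\eta^3=1\}$$
is a once punctured torus. It is a model of type $(3)$, with $\psi=|\xi|^2+|\eta|^2$. Written as $\{\zeta=\eta^2,\ \xi^2+\eta\zeta=1\}\subset\C^3$, it is also a model of type $(2,2)$. A product of models is a model, whose type is the concatenation of their types.

The following three propositions carry the proof.
\vskip 0.1in
\noindent
{\bf Proposition 2.3.} {\it Let $m\ge1$.

(1) For every $A>0$,
$$w(S(1)^m\times D(A))\ \ge\ \big((m+1)!\,A\big)^{1/(m+1)}-2m-1.$$

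(2) For every $a>0$, $\R^{2m+2}$ embeds in $S(a)^m\times\R^2$.}
\vskip 0.1in
\noindent
{\bf Proposition 2.4.} {\it Let $V=\{F_i(z',z)=0,\ 1\le i\le k\}$ be an affine model of dimension $m$, where $z$ is one of the coordinates and $z'$ denotes the others. Then there is $R\in\C$ such that the equations
$$F_i(z',\,u^2+v^3-R)=0,\qquad 1\le i\le k, \leqno(2.1)$$
in the variables $(z',u,v)$ define an affine model of dimension $m+1$.}
\vskip 0.1in
\noindent
{\bf Proposition 2.5.} {\it Suppose that there is an affine model of dimension $m\ge1$ and type $(d_1,\dots,d_k)$. Let $Y$ be a projective manifold of dimension $m+k$, with a K\"ahler form $\omega$ and a very ample line bundle $L$. Let $M\subset Y$ be the zero set of a transverse holomorphic section of $L^{d_1}\oplus\dots\oplus L^{d_k}$. Then $(M,\omega)$ has enough handles.}
\vskip 0.1in
We prove Proposition 2.3 in Section 3, and the other two in Section 4.

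For a real number $d>0$, let $\nu(d)$ be the number of finite words in the letters $2$ and $3$ whose product is at most $d/3$. The empty word has product $1$. Thus
$$\nu(d)=\sum_{2^r3^s\le d/3}\binom{r+s}{r}.\leqno(2.2)$$
For $d=3,6,9,12,18,24,27,36$, its values are $1,2,3,4,6,7,8,11$.
\vskip 0.1in
\noindent
{\bf Theorem 2.6.} {\it Let $Y$ be a projective manifold of dimension $m+k$, $m\ge1$, with a K\"ahler form and a very ample line bundle $L$. Let $M$ be the zero set of a transverse holomorphic section of $L^{d_1}\oplus\dots\oplus L^{d_k}$, $d_i\ge1$. Let $q$ be the number of $i$ with $d_i=2$. If
$$\lfloor q/2\rfloor+\sum_{i=1}^k\nu(d_i)\ \ge\ m,\leqno(2.3)$$
then $M$ has enough handles, and $\R^{2m+2}$ embeds in $M\times\R^2$.}
\vskip 0.1in
\noindent
{\bf Proof:} We claim that for integers $d\ge1$ and $0\le j\le\nu(d)$ there is an affine model of dimension $j$ and type $(d)$.

Start from the model $F=z$, and label $z$ with the empty word. Whenever we apply Proposition 2.4 to a variable with label $W$, we give the new variables $u$ and $v$ the labels $W2$ and $W3$. Let $P(z)$ be the product of the letters in the label of a variable $z$. At every stage, each monomial $\prod z^{n(z)}$ of $F$ satisfies
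$$\sum_z\frac{n(z)}{P(z)}\le1.\leqno(2.4)$$
Indeed, this holds at the start. The substitution (2.1) replaces $z^n$ by a combination of monomials $u^{2r}v^{3s}$ with $r+s\le n$, and
$$\frac{2r}{2P(z)}+\frac{3s}{3P(z)}\le\frac n{P(z)}.$$
It follows from (2.4) that $\deg F\le\max_zP(z)$.

Now list the $\nu(d)$ words of product at most $d/3$ in order of nondecreasing length, and apply Proposition 2.4 to the variables labeled by the first $j$ of them, in turn. Every proper initial segment of a listed word occurs earlier in the list, so each variable is present when its turn comes. All labels which occur have product at most $d$. This proves the claim.

Take the product of such models, one for each $d_i\ne2$, with copies of the model $E$ of type $(2,2)$. Use the point model for each quadric which is left over. By (2.3), the dimensions can be chosen to add up to exactly $m$. The result is a model of type $(d_1,\dots,d_k)$. The theorem now follows from Propositions 2.5 and 2.3(2).
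\vskip 0.1in
\noindent
{\bf Corollary 2.7.} {\it Let $M\subset\P^{m+1}$ be a smooth hypersurface of degree $d$. Suppose that $d\ge3m^{1.27}$, or that $m\le4$ and $d\ge3m$. Then $M$ has enough handles, and $\R^{2m+2}$ embeds in $M\times\R^2$.}
\vskip 0.1in
\noindent
{\bf Proof:} For $m\le4$ we have $\nu(3m)=m$. In general, put $n(d)=\nu(d)+1$. Sorting the nonempty words by their first letter, we get
$$n(d)=1\quad(d<3),\qquad n(d)=n(d/2)+n(d/3)\quad(d\ge3).$$
Let $\alpha=1/1.27$. Then $2^{-\alpha}>0.5793$ and $3^{-\alpha}>0.4210$, so that $2^{-\alpha}+3^{-\alpha}>1$. Induction on $\lfloor d\rfloor$ gives $n(d)>(d/3)^\alpha$ for all $d>0$. If $d\ge3m^{1.27}$, then $n(d)>m$, that is, $\nu(d)\ge m$.
\vskip 0.1in
\noindent
{\bf Theorem 2.8.} {\it Let $M\subset\P^{k+2}$ be a smooth complete intersection surface of degrees $d_1,\dots,d_k$, and let $\sigma=\sum(d_i-1)$.

(1) If $\sigma\le2$, then $M$ is uniruled and $w(M\times\R^2)<\infty$.

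(2) If $\sigma\ge4$, then $M$ has enough handles, and $\R^6$ embeds in $M\times\R^2$.}
\vskip 0.1in
Since $K_M={\cal O}(\sigma-3)$, the surfaces in (2) are those of general type, and the omitted value $\sigma=3$ gives the K3 surfaces.
\vskip 0.1in
\noindent
{\bf Proof:} In case (1), $M$ is a del Pezzo surface, and the bound recalled in the introduction applies.

In case (2), choose integers $1\le e_i\le d_i$ with $\sum(e_i-1)=4$. The point model takes care of every $e_i=1$. So it is enough to find models of dimension two of the five types
$$(3,3),\quad(2,2,3),\quad(2,2,2,2),\quad(2,4),\quad(5).$$
The product $E\times E$ gives the first three. Two applications of Proposition 2.4 to the point give a model
$$V=\{(u^2+v^3-R')^2+z^3=R\}\subset\C^3.$$
The same complex manifold is cut out transversally in $\C^4$ by
$$\zeta=v^2,\qquad(u^2+v\zeta-R')^2+z^3=R,$$
which is of type $(2,4)$. Finally, change coordinates in $\C^3$ by $z=x-v^2$. The two terms $v^6$ cancel, and the equation of $V$ becomes
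$$u^4+2u^2v^3+x^3-3x^2v^2+3xv^4-2R'(u^2+v^3)+R'^2-R=0.$$
It has degree five. Propositions 2.5 and 2.3(2) finish the proof.

\section{Stacking a simplex}

In this section we prove Proposition 2.3. We view a ball as the Lagrangian product of a simplex and a cube. We wrap $m$ directions of the simplex around a torus, and use the last direction to stack the columns which land over the same point.

For $t\in\R^m$, write $|t|=t_1+\dots+t_m$. Put
$$\Delta(c)=\{t:\ t_i>0,\ |t|<c\},$$
$$\Omega(c)=\{(t,p,x,y):\ t\in\Delta(c),\ 0<x<c-|t|,\ p\in(0,1)^m,\ y\in(0,1)\},$$
with the form $\sum dt_i\wedge dp_i+dx\wedge dy$. We recall Traynor's observation.
\vskip 0.1in
\noindent
{\bf Lemma 3.1 (\cite{T}, \cite{S}).} {\it If $c'<c$, then $B^{2m+2}(c')$ embeds in $\Omega(c)$.}
\vskip 0.1in
The embedding is the product of $m+1$ copies of an area preserving embedding $D(c')\to(0,\infty)\times(0,1)$ whose first coordinate at $z$ is less than $\pi|z|^2+(c-c')/(m+1)$.

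Let $\prec$ be the lexicographic order on $\Z^m$.
\vskip 0.1in
\noindent
{\bf Definition 3.2.} {\it A smooth function $\chi:\R^m\to\R$ is $c$-admissible if

(1) $\partial_i\chi(t)=0$ whenever $t_i\in\Z$;

(2) $\chi(t+n)-\chi(t)\ge c-|t|$ for all $t\in\Delta(c)$ and all $n\in\Z^m$ with $n\succ0$.}
\vskip 0.1in
The $c$-admissible functions form a convex set, and they are $c'$-admissible for $c'\le c$. Define
$$\Phi_\chi(t,p,x,y)=\Big(\big(t_i,\ p_i-y\,\partial_i\chi(t)\big)_{1\le i\le m}\ {\rm mod}\ \Z^2;\ \ x+\chi(t),\ y\Big).\leqno(3.1)$$
\vskip 0.1in
\noindent
{\bf Lemma 3.3.} {\it If $\chi$ is $c$-admissible, then $\Phi_\chi$ embeds $\Omega(c)$ in $S(1)^m\times\R^2$.}
\vskip 0.1in
\noindent
{\bf Proof:} The pull-back of the symplectic form differs from the form of $\Omega(c)$ by
$$-\sum_i dt_i\wedge d(y\,\partial_i\chi)+d\chi\wedge dy=-y\sum_{i,j}\partial_i\partial_j\chi\;dt_i\wedge dt_j=0.$$
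If $t_i\in\Z$, then $p_i-y\,\partial_i\chi(t)=p_i\in(0,1)$ by (1). Hence the image misses the puncture in every factor.

Suppose that $(t,p,x,y)$ and $(t',p',x',y')$ have the same image. Then $y=y'$ and $t'=t+n$ with $n\in\Z^m$. If $n\ne0$, we may assume $n\succ0$. By (2),
$$x'+\chi(t')>\chi(t+n)\ge\chi(t)+c-|t|>\chi(t)+x,$$
a contradiction. So $t=t'$. It follows that $x=x'$ and $p\equiv p'$ mod $\Z^m$, whence $p=p'$.
\vskip 0.1in
\noindent
{\bf Lemma 3.4.} {\it For every integer $c\ge1$ there is a $c$-admissible function $\chi_c$ such that
$$0<x+\chi_c(t)<\binom{c+2m}{m+1}\qquad\mbox{on }\Omega(c).$$}
\vskip 0.1in
\noindent
{\bf Proof:} Let $\N=\{0,1,2,\dots\}$. Put $H(l)=\max(c+m-|l|,0)$ for $l\in\N^m$, and $H(l)=0$ for all other $l\in\Z^m$. The sum of all $H(l)$ counts the pairs $(l,r)\in\N^m\times\N$ with $|l|+r\le c+m-1$. Hence
$$\sum_lH(l)=\binom{c+2m}{m+1}.\leqno(3.2)$$
Choose a smooth function $b\ge0$ with compact support in $(-1,1)$ such that $\sum_{r\in\Z}b(s-r)=1$. It is constant near each integer. Put
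$$\beta(t)=\prod_ib(t_i),\qquad\Lambda(j)=\sum_{l\prec j}H(l),\qquad\chi_c(t)=\sum_{j\in\Z^m}\beta(t-j)\Lambda(j).$$
Condition (1) holds because $b'$ vanishes on $\Z$.

Let $t\in\Delta(c)$. If $\beta(t-j)\ne0$, then $|t_i-j_i|<1$ for all $i$. So $j\in\N^m$ and $|j|<|t|+m$, which gives $H(j)>c-|t|$. For $n\succ0$ we have $\Lambda(j+n)-\Lambda(j)\ge H(j)$. Therefore
$$\chi_c(t+n)-\chi_c(t)=\sum_j\beta(t-j)\big(\Lambda(j+n)-\Lambda(j)\big)>c-|t|.$$
This is (2). In the same way, on $\Omega(c)$,
$$0<x+\chi_c(t)<\sum_j\beta(t-j)\big(H(j)+\Lambda(j)\big)\le\sum_lH(l).$$
\vskip 0.1in
\noindent
{\bf Proof of Proposition 2.3:} (1) Let
$$c=\big\lfloor((m+1)!\,A)^{1/(m+1)}\big\rfloor-2m.$$
There is nothing to prove unless $c\ge1$. In that case
$$\binom{c+2m}{m+1}\le\frac{(c+2m)^{m+1}}{(m+1)!}\le A.$$
By Lemmas 3.3 and 3.4, $\Omega(c)$ embeds in $S(1)^m\times(0,A)\times(0,1)$. The rectangle is symplectomorphic to $D(A)$. By Lemma 3.1, the width is at least $c$.

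(2) By scaling, we may assume $a=1$. The union of the $\Omega(c)$ is $((0,\infty)\times(0,1))^{m+1}$, which is symplectomorphic to $\R^{2m+2}$. Exhaust it by compact sets $K_c\subset\Omega(c)$, $c=1,2,\dots$, with $K_c$ in the interior of $K_{c+1}$. Write $\Phi_c=\Phi_{\chi_c}$.

The functions $(1-s)\chi_{c+1}+s\chi_c$, $0\le s\le1$, are $c$-admissible. By Lemma 3.3, they give a smooth path of embeddings of $\Omega(c)$ from $\Phi_{c+1}|_{\Omega(c)}$ to $\Phi_c$. Since $\Omega(c)$ is convex, this path is generated by a time dependent Hamiltonian on its moving image. Cut this Hamiltonian off outside a neighborhood of the moving image of $K_c$. We obtain a compactly supported symplectomorphism $g_c$ of $S(1)^m\times\R^2$ with
$$g_c\circ\Phi_{c+1}=\Phi_c\quad\mbox{on }K_c.$$
The embeddings $\Psi_c=g_1\circ\dots\circ g_{c-1}\circ\Phi_c$ satisfy $\Psi_{c+1}=\Psi_c$ on $K_c$. Together they define an injective symplectic map on $\bigcup K_c$, which is the required embedding.

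\section{Proof of Propositions 2.4 and 2.5}

We begin with two standard lemmas. The first is the patching argument behind the uniqueness of the symplectic structure of a Stein manifold (cf. \cite{EG}).
\vskip 0.1in
\noindent
{\bf Lemma 4.1.} {\it Let $\rho$ be a smooth strictly plurisubharmonic function with compact sublevel sets on a complex manifold $U$. Let $r_0<r_1$, and let $\phi$ be smooth and plurisubharmonic on $\{\rho<r_1\}$. Then there is a smooth plurisubharmonic function $\tilde\phi$ on $U$ such that $\tilde\phi=\phi$ on $\{\rho\le r_0\}$, and $\tilde\phi=K\rho+K'$ outside a compact set, for some constants $K>0$ and $K'$. If $\phi$ is strictly plurisubharmonic, so is $\tilde\phi$.}
\vskip 0.1in
\noindent
{\bf Proof:} Choose a smooth convex function $\theta$ with $\theta(s)=|s|/2$ for $|s|\ge1$, and put
$$\mu(s,s')=\frac{s+s'}2+\theta(s-s').$$
The function $\mu$ is convex, and its two partial derivatives are nonnegative with sum $1$. So $\mu$ of two (strictly) plurisubharmonic functions is (strictly) plurisubharmonic. Also $\mu(s,s')=\max(s,s')$ when $|s-s'|\ge1$.

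Fix $r_0<r'<r''<r_1$. For large $K$ we have $K(\rho-r')<\phi-1$ on $\{\rho\le r_0\}$, and $K(\rho-r')>\phi+1$ on $\{\rho=r''\}$. Let $\tilde\phi$ be $\mu(\phi,K(\rho-r'))$ on $\{\rho\le r''\}$ and $K(\rho-r')$ elsewhere.
\vskip 0.1in
\noindent
{\bf Lemma 4.2.} {\it Let $(V,d\lambda)$ be an exact symplectic manifold, $U\subset V$ a relatively compact open set and $Z\subset U$ a compact set. If a smooth $1$-form $\lambda'$ on $U$ is sufficiently $C^1$-close to $\lambda$, then a neighborhood of $Z$ in $(V,d\lambda)$ embeds in $(U,d\lambda')$.}
\vskip 0.1in
\noindent
{\bf Proof:} The forms $\omega_s=(1-s)d\lambda+s\,d\lambda'$ are symplectic on $U$. The Moser vector field, defined by $\iota_{X_s}\omega_s=\lambda-\lambda'$, is smooth and uniformly small. Its flow from a small neighborhood of $Z$ therefore stays in $U$ up to time one. The time one map is the embedding.
\vskip 0.1in
\noindent
{\bf Proof of Proposition 2.4:} Let $\psi$ be as in Definition 2.2. Choose $r>0$ so that the open set
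$$V_r=V\cap\{|z|<r\}$$
has enough handles for $\omega_\psi$. By Sard's theorem, there is $R$ with $|R|>2r$ such that $-R$ is not a critical value of $z|_V$. Let $V'$ be the set defined by (2.1).

The map $(z',u,v)\mapsto(z',u^2+v^3-R)$ is a submersion except where $u=v=0$. There $z=-R$, and the image of the differential is the hyperplane $dz=0$. By the choice of $R$, the map is transverse to $V$. So $V'$ satisfies the transversality condition of Definition 2.2. We identify it with the submanifold
$$V'=\{z+R=u^2+v^3\}\subset V\times\C^2.$$

The function $-\log|z+R|$ is harmonic on $\{|z|<2r\}$. By Lemma 4.1, there is a smooth subharmonic function $h$ on $\C$ which agrees with it on $\{|z|\le r\}$. On $V\times\C^2$, put
$$\psi'=\psi+|u|^2e^{h(z)}+|v|^2e^{2h(z)/3}.\leqno(4.1)$$
The last two terms are smooth. They are plurisubharmonic, because their logarithms are. The Levi form of $\psi$ is positive on every vector with a nonzero component along $V$. The Levi form of the sum of the last two terms is positive on every nonzero vector tangent to $\C^2$. Hence $\psi'$ is strictly plurisubharmonic on $V\times\C^2$, and so on $V'$.

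Choose a holomorphic sixth root $\gamma(z)$ of $z+R$ on $\{|z|<r\}$, and put
$$\xi=u/\gamma(z)^3,\qquad\eta=v/\gamma(z)^2.$$
This identifies $V'\cap\{|z|<r\}$ biholomorphically with $V_r\times E$, and it turns (4.1) into
$$\psi'=\psi+|\xi|^2+|\eta|^2.$$
Thus $\omega_{\psi'}$ is a product form on $V_r\times E$. Both factors have enough handles, and so does $V'$.
\vskip 0.1in
\noindent
{\bf Proof of Proposition 2.5:} Let $V=\{F_1=\dots=F_k=0\}\subset\C^N$, $N=m+k$, be the model, with its function $\psi$.

Fix a point $o\in Y$. Since $L$ is very ample, it has sections $s_0,\dots,s_N$ with $s_0(o)\ne0$ such that the functions $z_j=s_j/s_0$ are coordinates centered at $o$ on a ball $B\subset Y$. Write $\omega=i\partial\bar\partial\phi$ on $B$. After subtracting a pluriharmonic polynomial, we have
$$\phi(z)=Q(z)+O(|z|^3),$$
where $Q$ is a positive definite Hermitian form. Hence $\epsilon^{-2}\phi(\epsilon z)\to Q(z)$ as $\epsilon\to0$, with all derivatives, on compact subsets of $\C^N$. For a function $f$, let $\lambda_f=\frac i2(\bar\partial f-\partial f)$, so that $d\lambda_f=i\partial\bar\partial f$.

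We first show that $(V,\omega_Q)$ has enough handles. The function $\rho=Q|_V$ has compact sublevel sets. Choose $r_0$ so that $\{\rho<r_0\}$ has enough handles for $\omega_\psi$, and apply Lemma 4.1 to $\psi$. Then $(V,\omega_{\tilde\psi})$ has enough handles, and $\tilde\psi-K\rho-K'$ has compact support. The segment from $\omega_{\tilde\psi}$ to $K\omega_Q$ consists of K\"ahler forms, and its derivative has a compactly supported primitive. By Moser's argument, the two forms are diffeomorphic. So there is an embedding of some $S(a)^m$ in $(V,\omega_Q)$ whose image has compact closure $Z$. Fix a relatively compact open set $U\subset V$ containing $Z$.

Next we plant $U$ in a complete intersection. Since $\deg F_i\le d_i$, the expression
$$\sigma_i^\epsilon=s_0^{d_i}\,F_i(z/\epsilon)\leqno(4.2)$$
is a global holomorphic section of $L^{d_i}$. On $B$, the section $\sigma^\epsilon=(\sigma_1^\epsilon,\dots,\sigma_k^\epsilon)$ is transverse, with zero set $B\cap\epsilon V$. For small $\epsilon$, the map $j_\epsilon(z)=\epsilon z$ takes $\overline U$ into $B$, and $\epsilon^{-2}j_\epsilon^*\lambda_\phi$ is as $C^1$-close to $\lambda_Q$ on $\overline U$ as we wish. Fix such an $\epsilon$.

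The section $\sigma^\epsilon$ may fail to be transverse outside $B$. By Bertini's theorem, there are everywhere transverse sections $\sigma'$ arbitrarily close to it. Let $M'$ be the zero set of $\sigma'$. The implicit function theorem, applied in the fibers of a tubular neighborhood, gives a smooth embedding $j':\overline U\to M'\cap B$ which tends to $j_\epsilon$ in $C^2$ as $\sigma'\to\sigma^\epsilon$. So we can arrange that
$$\lambda'=\epsilon^{-2}j'^*\lambda_\phi$$
is close enough to $\lambda_Q$ for Lemma 4.2. A neighborhood of $Z$ then embeds in $(M',\epsilon^{-2}\omega)$. Therefore $(M',\omega)$ has enough handles.

Finally, the transverse sections form a Zariski open subset of a complex vector space, and this set is path connected. A smooth path in it gives a smooth isotopy of submanifolds of $Y$ from $M'$ to $M$. The restrictions of $\omega$ along this isotopy are symplectic and cohomologous. By Moser's theorem, $(M,\omega)$ is symplectomorphic to $(M',\omega)$.

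\section{The Gromov width of closed products}

\noindent
{\bf Theorem 5.1.} {\it Let $(M,\omega)$ be a closed symplectic $2m$-manifold with enough handles, for instance any manifold in Theorem 2.6, Corollary 2.7 or Theorem 2.8(2). Then there are $\kappa,\kappa'>0$ such that
$$\kappa A^{1/(m+1)}\le w(M\times D(A))\le w(M\times S^2(A))\le\kappa'A^{1/(m+1)}\qquad\mbox{for }A\ge1.$$}
\vskip 0.1in
\noindent
{\bf Proof:} The ball $B^{2m+2}(c)$ has volume $c^{m+1}/(m+1)!$, which gives the upper bound. Suppose that $S(a)^m$ embeds in $M$. Rescaling Proposition 2.3(1), we get
$$w(M\times D(A))\ \ge\ \big((m+1)!\,a^mA\big)^{1/(m+1)}-(2m+1)a.\leqno(5.1)$$
This gives the lower bound for large $A$. On a bounded range of $A\ge1$, it follows from $w(M\times D(1))>0$.
\vskip 0.1in
\noindent
{\bf Remark 5.2:} The fiber $M\times\{pt\}$ shows that the Seshadri constant of the K\"ahler class of $M\times S^2(A)$ is at most $(\int_M\omega^m)^{1/m}$ at every point, whatever $A$ is. For a quintic surface this bound is $\sqrt5$, while the Gromov width grows like $A^{1/3}$. The same example shows that $w(M\times M')$ is not bounded by any function of $\min(w(M),w(M'))$, even for simply connected projective manifolds.
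\vskip 0.1in
\noindent
{\bf Remark 5.3:} A closed surface of positive genus and area one contains $S(1)$ as an open set of full measure. If $M$ is a product of $m$ such surfaces, we can take $a=1$ in (5.1). Then $w(M\times S^2(A))$ differs from the volume bound by at most $2m+1$. For a hypersurface, our argument does not give the sharp constant.

\section{The remaining degrees}

The results above support the following answer to the Question.
\vskip 0.1in
\noindent
{\bf Conjecture 6.1.} {\it Let $M$ be a projective manifold with a K\"ahler form. Then $w(M\times\R^2)$ is finite if and only if $M$ is uniruled.}
\vskip 0.1in
For smooth hypersurfaces of dimension $m$ and degree $d$, the present state is as follows.
$$\begin{array}{c|c|c|c}
m&\mbox{finite}&\mbox{not decided here}&\mbox{infinite}\\ \hline
1&d\le2&\mbox{none}&d\ge3\\
2&d\le3&d=4&d\ge5\\
3&d\le4&5\le d\le8&d\ge9\\
4&d\le5&6\le d\le11&d\ge12\\
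\mbox{any}&d\le m+1&&d\ge3m^{1.27}
\end{array}$$
By Proposition 2.5, any affine model of smaller degree improves the last column, as the quintic model does for surfaces. We do not know whether a K3 surface has enough handles. If it does not, the Calabi-Yau case of Conjecture 6.1 will need a different construction.

\end{document}
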